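\documentclass[a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\smallsetminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\df}{def}

\title{A constant-factor approximation for minimum-cost $k$-connected subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We give a deterministic polynomial-time algorithm that approximates the cheapest $k$-vertex-connected spanning subgraph of a graph or digraph within an absolute constant factor, for every $k$ and every number of vertices. The algorithm rounds the set-pair relaxation, whose integrality gap is therefore bounded too.
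\end{abstract}

\section{Introduction}

A network that is to survive the failure of any $k-1$ of its nodes has to be $k$-connected. The \emph{$k$-connected subgraph problem} asks for the cheapest way to build one: given an integer $k$ and a $k$-connected graph or digraph on a set $V$ of $n>k$ vertices, with non-negative costs on its edges, find a $k$-connected spanning subgraph of minimum cost. The problem is NP-hard. Its analogue for edge-connectivity can be approximated within a factor of two~\cite{KV}. It has been a long-standing question whether any constant factor is attainable for vertex-connectivity; see~\cite{CV}.

The usual lower bound on the optimum is the \emph{set-pair relaxation} of Frank and Jord\'an~\cite{FJ}. It gives each edge a value in $[0,1]$ and requires, for all disjoint non-empty $A,B\sub V$, that the edges from $A$ to $B$ have total value at least $k-|V\sm(A\cup B)|$.

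Cheriyan, Vempala and Vetta~\cite{CVV} used this relaxation to obtain a ratio of $O(\log k)$ for graphs with $n\ge 6k^2$. After further progress by Kortsarz and Nutov~\cite{KN}, Fakcharoenphol and Laekhanukit~\cite{FL} reached $O(\log^2k)$ without any assumption on~$n$. The best general bound that we know of is due to Nutov:

\begin{THM}[\cite{N14}]\label{thm:nutov}
In graphs and in digraphs, the $k$-connected subgraph problem can be approximated within $O\bigl(\log (2k)\cdot\log\frac{2n}{n-k}\bigr)$.
\end{THM}

The algorithms behind these bounds raise the connectivity one unit at a time, which loses a factor of $\log k$. Cheriyan and V\'egh avoided this loss when $n$ is much larger than~$k$:

\begin{THM}[\cite{CV}]\label{thm:cv}
In undirected graphs with $n\ge k^3(k-1)+k$, the $k$-connected subgraph problem can be approximated within a factor of~$6$.
\end{THM}

Fukunaga, Nutov and Ravi~\cite{FNR} lowered the threshold to about $k^3$, and Nutov~\cite{N22} brought the ratio close to $4$ for still larger~$n$. Theorem~\ref{thm:cv} thus has the kind of ratio one hopes for, but it excludes digraphs and most values of $k$. Theorem~\ref{thm:nutov} excludes nothing, but its ratio can be of order $\log^2 n$. Our main result has neither drawback:

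\begin{THM}\label{thm:main}
For all $n>k\ge1$, the $k$-connected subgraph problem can be approximated in deterministic polynomial time within a factor of $10^4$ in digraphs, and of $2\cdot10^4$ in graphs. Both ratios hold with respect to the optimum of the set-pair relaxation.
\end{THM}

Here $k$ is part of the input. We have not tried to optimise the constants.

Our task is to buy an edge across every separation of order less than $k$. We call these separations \emph{obstructions}. They cannot be uncrossed freely, because a corner of two obstructions may have an empty side. Indeed, the relaxation has vertices all of whose values are small~\cite{ACL}.

One step of our approach resembles the proof of the Splinter Lemma of Elbracht, Kneip and Teegen~\cite{EKT}, which they devised to build trees of tangles. That lemma selects nested representatives from given sets of separations. Its proof commits to one suitable separation and discards all those that cross it, whose role is taken over by their corners. We do the same with the constraints of the relaxation. We commit to one obstruction whose constraint holds with equality, insist that it keep doing so, and discard all constraints not comparable with it. The Splinter Lemma shows that the remaining linear program is integral, and many of the discarded constraints follow from those of their corners. In the terms of Section~\ref{sec:terms} this yields:

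\begin{LEM}[Anchor Lemma]\label{lem:anchor}
Let $y$ be a fractional cover on $X'$, and let $(A_0,B_0)$ be a $y$-tight obstruction in~$X'$. Then we can find a set of links that hits every obstruction $(A,B)$ in $X'$ with $A\cap A_0\ne\emptyset$ and $B\cap B_0\ne\emptyset$, and whose cost is at most the sum of $c_ey_e$ over all links $e$ with an end in $A_0\cup B_0$.
\end{LEM}

We prove this in Section~\ref{sec:anchor}. An anchor $(A_0,B_0)$ is only useful if its sides are not too small, and Section~\ref{sec:applanchor} says how large they need to be. To get rid of smaller obstructions we use a second, purely combinatorial lemma, the Growth Lemma of Section~\ref{sec:growth}. The two are combined in Section~\ref{sec:applgrowth} to prove Theorem~\ref{thm:main}.

Several of our tools are classical. Proving integrality through a nested family of tight constraints goes back to Edmonds and Giles~\cite{EG}, and Lemma~\ref{lem:basis} is a version of the uncrossing lemma of Jain~\cite{J}. Corollary~\ref{cor:container} is a form of the theorem of Frank and Tardos~\cite{FT} on rooted connectivity, with an auxiliary root as used by Khuller and Raghavachari~\cite{KR}. The plan of removing small obstructions first, by a few rooted subproblems, is that of Cheriyan and V\'egh~\cite{CV}.

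For polyhedral terms and facts we refer to~\cite{GLS,S}. Throughout, `we can find' means that we can do so in deterministic polynomial time.

\section{Pairs and obstructions}\label{sec:terms}

We work in a bipartite setting, following~\cite{FJ}. Let $X$ and $Y$ be disjoint finite sets and $m\ge1$ an integer. We are given a set $H\sub X\times Y$ of \emph{edges} and a set $E\sub X\times Y$ of \emph{links}, and each link $e$ has a rational cost $c_e\ge0$. Adjacency refers to~$H$. In our application $X$ and $Y$ will be copies of $V$, and $m=n-k$. Every statement below has a mirror image in which $X$ and $Y$ are exchanged.

A \emph{pair} is a tuple $p=(A,B)$ with \emph{first side} $A\sub X$ and \emph{second side} $B\sub Y$. It is \emph{proper} if both sides are non-empty, and it is \emph{in} $X'\sub X$ if $A\sub X'$. Given a second pair $q=(A',B')$, we write $p\le q$ if $A\sub A'$ and $B\supseteq B'$, and we put
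\[ p\wedge q=(A\cap A',\,B\cup B'),\qquad p\vee q=(A\cup A',\,B\cap B'). \]
Let $\chi_p$ be the indicator function of $A\times B$. Pointwise on $X\times Y$ we have
\begin{equation}\label{eq:chi}
\chi_p+\chi_q\ \ge\ \chi_{p\wedge q}+\chi_{p\vee q}.
\end{equation}

The \emph{deficiency} of $p$ is
\[ \df(p)=|A|+|B|-m-|H\cap(A\times B)|. \]
An \emph{obstruction} is a proper pair with no edge between its sides and with $|A|+|B|>m$. A set $J$ of links \emph{hits} it if $J$ meets $A\times B$.

For $y\in\mathbb R_{\ge0}^E$ let $y(p)$ be the sum of $y_e$ over the links in $A\times B$. The \emph{slack} of $p$ is $\sigma_y(p)=y(p)-\df(p)$. By~\eqref{eq:chi},
\begin{equation}\label{eq:submod}
\sigma_y(p)+\sigma_y(q)\ \ge\ \sigma_y(p\wedge q)+\sigma_y(p\vee q),
\end{equation}
and equality here forces equality in~\eqref{eq:chi} on the support of~$y$. We call $p$ \emph{$y$-tight} if $y(p)=\df(p)>0$. Tight pairs are proper.

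The vector $y$ is a \emph{fractional cover on $X'$} if all obstructions in $X'$ have non-negative slack. These vectors form a polyhedron $P(X')$. The obstructions with respect to $H\cup J$ are those obstructions with respect to $H$ that $J$ does not hit, so a fractional cover remains one when $H$ is enlarged.

We shall deduce Theorem~\ref{thm:main} from the following.

\begin{THM}\label{thm:round}
Given a rational fractional cover $z$ on $X$, we can find a set of links of cost at most $10^4\,c\cdot z$ that hits all obstructions.
\end{THM}

Fix such a $z$. For a subset $S$ of $X$ or of $Y$ let $w(S)$ be the sum of $c_ez_e$ over the links with an end in~$S$. Thus $w$ is additive and $w(X)=w(Y)=c\cdot z$. Restricting $z$ to the links with an end in $X'$ shows that the minimum cost of a point in $P(X')$ is at most~$w(X')$.

\begin{LEM}\label{lem:trim}
Given a proper pair $p=(A,B)$ with $\df(p)>0$, we can find an obstruction $p'=(A',B')$ with $A'\sub A$, $B'\sub B$ and $\df(p')\ge\df(p)$, such that $B'=B$ or $|B'|\ge m$.
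\end{LEM}

\begin{proof}
Suppose that there is an edge $ab$ between the sides. Then they are not both singletons, as the deficiency would be $1-m\le0$. Delete $a$ if the first side has another element, and delete $b$ otherwise. This does not lower the deficiency, so by repeating it we reach an obstruction. If we ever deleted a vertex from the second side, then $|A'|=1$ and hence $|B'|\ge m$.
\end{proof}

Consequently, under a fractional cover on $X'$ \emph{all} proper pairs in $X'$ have non-negative slack.

Slack can be minimised by a minimum cut computation. Join a source to each vertex of $X'$, and each vertex of $Y$ to a sink, by arcs of capacity~$1$. Add the edges that start in $X'$ with capacity $1$, and the links $e$ that start in $X'$ with capacity~$y_e$. The cut that has $A\cup(Y\sm B)$ on the side of the source has capacity $\sigma_y(A,B)+|X'|+|Y|-m$. We may also force given vertices into or out of $A$ and~$B$. Hence all linear programs in this paper have polynomial-time separation oracles, and we can find optimal vertices for them~\cite{GLS}.

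\begin{LEM}\label{lem:findtight}
Let $y$ be a fractional cover on $X'$ for which some pair in $X'$ is tight. Then we can find a tight obstruction in~$X'$. If some tight pair in $X'$ has a second side larger than $m/2$, then so does the obstruction found.
\end{LEM}

\begin{proof}
For each link $ab$ in the support of $y$, minimise the slack subject to $a\in A$ and $b\in B$. Use the minimum cut with the smallest source side, which maximises~$B$. The resulting pairs of slack zero are tight, and one of them, $p$ say, has a largest second side among all tight pairs in~$X'$. The obstruction $p'$ from Lemma~\ref{lem:trim} is tight since $y(p')\le y(p)=\df(p)\le\df(p')\le y(p')$.
\end{proof}

\section{The Anchor Lemma}\label{sec:anchor}

We begin by stating the Splinter Lemma in the case that we need. A \emph{separation} of a finite set $\Omega$ is a tuple $(C,D)$ with $C\cup D=\Omega$. Its \emph{inverse} is $(D,C)$, and $(C,D)\le(C',D')$ means that $C\sub C'$ and $D\supseteq D'$. Two separations are \emph{nested} if they are comparable, possibly after inverting one, and they \emph{cross} otherwise. Their \emph{corners} are $(C\cap C',D\cup D')$ and the three separations obtained in the same way after inverting one or both. In the lemma a separation is identified with its inverse.

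\begin{LEM}[Splinter Lemma~\cite{EKT}]\label{lem:splinter}
Let $S_1,\dots,S_\ell$ be non-empty sets of separations of~$\Omega$. Suppose that any two crossing separations $s\in S_i\sm S_j$ and $s'\in S_j\sm S_i$ have a corner in $S_i\cup S_j$. Then some set of pairwise nested elements of $S_1\cup\dots\cup S_\ell$ meets every~$S_i$.
\end{LEM}

Let $\Omega=X\cup Y\cup\{\infty\}$, and view a pair $(A,B)$ as the separation $(A\cup(Y\sm B),\,\Omega\sm A)$. This is injective even up to inversion, because of the element~$\infty$. The pairs $p\wedge q$ and $p\vee q$ become corners of $p$ and~$q$. Two pairs become nested precisely when they are comparable or have disjoint first sides, and we then call them \emph{$X$-nested}. The mirror notion is \emph{$Y$-nested}.

\begin{LEM}\label{lem:basis}
Let $y\ge0$ have support $F$, and let $\T$ be a set of $y$-tight pairs. Suppose that whenever $p,q\in\T$ have intersecting first sides, each of $p\wedge q$ and $p\vee q$ has non-negative slack and lies in $\T$ if it is tight. Then $\T$ has an $X$-nested subset $\N$ such that the vectors $\chi_p|_F$ with $p\in\N$ span those with $p\in\T$.
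\end{LEM}

\begin{proof}
Restrict all $\chi_p$ to~$F$. For $\alpha\in\mathbb R^F$ let $S_\alpha=\{p\in\T\mid \alpha\cdot\chi_p\ne0\}$. There are only finitely many distinct such sets, and we apply Lemma~\ref{lem:splinter} to the non-empty ones.

Let $p\in S_\alpha\sm S_\beta$ and $q\in S_\beta\sm S_\alpha$ cross. Their first sides intersect, so by our hypothesis and~\eqref{eq:submod} both $p\wedge q$ and $p\vee q$ have slack zero. Hence
\[ \alpha\cdot(\chi_{p\wedge q}+\chi_{p\vee q})=\alpha\cdot(\chi_p+\chi_q)=\alpha\cdot\chi_p\ne0, \]
and one of these two corners, $r$ say, has $\alpha\cdot\chi_r\ne0$. Then $y(r)>0$, so $r$ is tight and lies in~$S_\alpha$.

We thus obtain an $X$-nested set $\N\sub\T$ meeting all non-empty~$S_\alpha$. Every vector orthogonal to the $\chi_p$ with $p\in\N$ is then orthogonal to all those with $p\in\T$.
\end{proof}

Call a set $\N$ of proper pairs \emph{tree-like} if its Hasse diagram under $\le$ is a forest and, for each link $e$, its members $p$ with $\chi_p(e)=1$ form a chain. An $X$-nested set of proper pairs is tree-like: members whose first sides share a vertex are comparable, so in particular the upper bounds of any one member form a chain. The same goes for $Y$-nested sets.

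\begin{LEM}\label{lem:tu}
Let $\F$ be a set of pairs, and let $y$ be a vertex of $\{y\ge0\mid \sigma_y(p)\ge0\text{ for all }p\in\F\}$ with support~$F$. Suppose that the vectors $\chi_p|_F$ of the tight pairs in $\F$ are spanned by those of a tree-like set $\N$ of tight pairs. Then $y$ is integral.
\end{LEM}

\begin{proof}
A pair of slack zero that is not tight has $\chi_p|_F=0$. As $y$ is a vertex, $y|_F$ is therefore the unique solution of the equations $y(p)=\df(p)$ with $p\in\N$.

If $p\le r\le q$ and $\chi_p(e)=\chi_q(e)=1$, then $\chi_r(e)=1$. So the members of $\N$ with $\chi_p(e)=1$ form a directed path in the Hasse diagram. Split each node of this directed forest into an arc, with incoming arcs at its tail and outgoing arcs at its head. This exhibits the matrix of our equations as a submatrix of a network matrix, so it is totally unimodular~\cite{S}.
\end{proof}

\begin{LEM}\label{lem:integral}
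A vertex $y$ of $P(X')$ is integral if $|X'|\le m$, and also if every $y$-tight pair in $X'$ has a second side of size at most~$m/2$.
\end{LEM}

\begin{proof}
Let $\F$ be the set of proper pairs in $X'$, and $\T$ the set of its tight members. Suppose that $|X'|\le m$, and let $p=(A,B)$ and $q=(A',B')$ in $\T$ have intersecting first sides. Then $p\wedge q$ is proper, while $p\vee q$ is either proper or has slack $m-|A\cup A'|\ge0$. So Lemmas~\ref{lem:basis} and~\ref{lem:tu} apply.

In the other case let $p$ and $q$ have intersecting second sides. Then $p\vee q$ is proper, while $p\wedge q$ is either proper or has slack $m-|B\cup B'|\ge0$. Now use the mirror image of Lemma~\ref{lem:basis}, followed by Lemma~\ref{lem:tu}.
\end{proof}

The support of an integral vector costs no more than the vector. Taking an optimal vertex of $P(Q)$ we obtain:

\begin{COR}\label{cor:container}
Given $Q\sub X$ with $|Q|\le m$, we can find links of total cost at most $w(Q)$ that hit all obstructions in~$Q$.\qed
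\end{COR}

We refer to buying these links as \emph{clearing}~$Q$.

\begin{proof}[Proof of Lemma~\ref{lem:anchor}]
Let $p_0=(A_0,B_0)$, and let $\F$ consist of the proper pairs in $X'$ that are comparable with~$p_0$. Consider the face of the polyhedron of Lemma~\ref{lem:tu} on which $p_0$ has slack zero. Each $(A,B)\in\F$ has $A\sub A_0$ or $B\sub B_0$, so this face contains the restriction of $y$ to the links with an end in $A_0\cup B_0$. Hence an optimal vertex $y'$ of the face obeys the required bound on the cost.

Let us show that $y'$ is integral. Let $\T_-$ and $\T_+$ be the sets of $y'$-tight pairs $p\in\F$ with $p\le p_0$ and $p\ge p_0$, respectively. If $p,q\in\T_-$ have intersecting first sides, then $p\wedge q$ and $p\vee q$ are proper and at most $p_0$, because their second sides contain~$B_0$. So Lemma~\ref{lem:basis} gives a spanning $X$-nested set $\N_-\sub\T_-$. Its mirror image gives a spanning $Y$-nested set $\N_+\sub\T_+$. We may add $p_0$ to both. The Hasse diagram of $\N_-\cup\N_+$ then consists of two trees glued at $p_0$, and each member of $\N_-$ is comparable with each member of~$\N_+$. Thus $\N_-\cup\N_+$ is tree-like, and $y'$ is integral by Lemma~\ref{lem:tu}.

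Now let $p$ be an obstruction in $X'$ whose sides meet $A_0$ and~$B_0$. Then $p\wedge p_0$ and $p\vee p_0$ are proper and so lie in~$\F$. By~\eqref{eq:submod},
\[ \sigma_{y'}(p)\ \ge\ \sigma_{y'}(p\wedge p_0)+\sigma_{y'}(p\vee p_0)-\sigma_{y'}(p_0)\ \ge\ 0. \]
Therefore the support of $y'$ hits~$p$.
\end{proof}

\section{Applications of the Anchor Lemma}\label{sec:applanchor}

Clearing all singletons in $X$ and in $Y$ costs at most $2\,c\cdot z$. We do this first and add the links bought to~$H$. From now on, then,
\begin{equation}\label{eq:codeg}
\text{\emph{each vertex has fewer than $m$ non-neighbours on the other side.}}
\end{equation}
The graph $H$ now stays fixed, although we shall apply the results above also to $H\cup J$ for sets $J$ of links. For $S\sub X$ let $M(S)$ be the set of vertices in $Y$ without a neighbour in $S$, and write $M(u)=M(\{u\})$.

Call $A\sub X$ \emph{bad} if it is the first side of an obstruction. Then $|M(A)|>m-|A|$, so by~\eqref{eq:codeg}
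\begin{equation}\label{eq:twins}
|M(u)\sm M(A)|<|A|\qquad\text{for all bad $A$ and all }u\in A.
\end{equation}
Put $\eps=1/400$. A set is \emph{small} if it has at most $\eps m$ elements.

\subsection{Obstructions without a small side}

If obstructions have large sides, then only few anchors can pass through any one vertex.

\begin{LEM}\label{lem:large}
Given a set $J_0$ of links, we can find either an obstruction with a small side that $J_0$ does not hit, or a set $J$ of links of cost at most $800\,c\cdot z$ such that $J_0\cup J$ hits all obstructions.
\end{LEM}

\begin{proof}
Start with $J=\emptyset$ and work with respect to $H\cup J_0\cup J$. As long as there is an obstruction, compute the least $\lambda\le1$ for which $\lambda z$ is a fractional cover on~$X$. Some obstruction is $\lambda z$-tight, and Lemma~\ref{lem:findtight} finds one, $(A_i,B_i)$ say. If it has a small side, return it. Otherwise apply Lemma~\ref{lem:anchor} to it and add the resulting links to $J$, at a cost of at most $w(A_i)+w(B_i)$.

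For $i<j$ the obstruction $(A_j,B_j)$ survived step $i$, so $A_i\cap A_j=\emptyset$ or $B_i\cap B_j=\emptyset$. Given $u\in X$, the sets $B_i$ with $u\in A_i$ are thus disjoint subsets of $M(u)$. By~\eqref{eq:codeg}, fewer than $1/\eps$ of them are not small. The same holds with $X$ and $Y$ exchanged. So we use at most $|X|/\eps$ anchors, at a total cost of at most $(w(X)+w(Y))/\eps$.
\end{proof}

\subsection{Sets slightly too large to be cleared}

A set of $m+d$ vertices can be cleared once $d$ of its vertices have been dealt with. If bad sets have size comparable with $d$, a bounded number of anchors achieves this.

\begin{LEM}\label{lem:peel}
Let $C\sub X$ have size $m+d$ with $d>0$, and let $J_0$ be a set of links. We can find either an obstruction $(A,B)$ in $C$ with $|A|<d/5$ that $J_0$ does not hit, or a set $J$ of links of cost at most $6w(C)$ such that $J_0\cup J$ hits all obstructions in $C$ with a small first side.
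\end{LEM}

\begin{proof}
We work with respect to $H\cup J_0$. Let $C_0=C$. Given $C_i$, compute an optimal vertex $y$ of $P(C_i)$. If $y$ is integral, buy its support and stop. Otherwise Lemmas~\ref{lem:integral} and~\ref{lem:findtight} give a $y$-tight obstruction $(A_i,B_i)$ in $C_i$ with $|B_i|>m/2$. If $|A_i|<d/5$, return it. If not, buy the links that Lemma~\ref{lem:anchor} provides for it, and put $C_{i+1}=C_i\sm A_i$.

If we reach $C_5$, then $|C_5|\le m$ and the vertex is integral by Lemma~\ref{lem:integral}. We therefore make at most six purchases, each of cost at most~$w(C)$.

Suppose that we stop with an integral vertex, and let $(A,B)$ be an obstruction in $C$ with $A$ small. If $A$ avoids all the $A_i$, the last purchase hits it. Otherwise let $i$ be minimal such that $A\cap A_i$ contains a vertex~$u$. Then $A\sub C_i$. The sets $B$ and $B_i$ lie in $M(u)$ and both have more than $m/2$ elements, so they intersect by~\eqref{eq:codeg}. Hence the links bought for $(A_i,B_i)$ hit $(A,B)$.
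\end{proof}

\section{The Growth Lemma}\label{sec:growth}

Lemma~\ref{lem:peel} leaves us with the bad sets of size less than $d/5$. Call a family of sets \emph{connected} if its intersection graph is connected. As long as connected families of such bad sets cover at most $m$ vertices, we can clear their maximal unions, which are disjoint. Our next lemma deals with the opposite case. It says that a large connected family of bad sets contains many vertices with nearly the same non-neighbours.

\begin{LEM}[Growth Lemma]\label{lem:growth}
Let $K$ be the union of a given connected family of bad sets of size at most $t$, let $v\in K$, and let $0<r\le|K|$. Then we can find $R\sub K$ with $|R|\ge r$ and $D\sub M(v)$ with $|M(v)\sm D|\le 4r+3t$ such that each vertex of $R$ has at most $2t$ neighbours in~$D$.
\end{LEM}

\begin{proof}
A \emph{route} from $S\sub K$ to $u\in K\sm S$ is a sequence $A_1,\dots,A_\ell$ of sets in our family such that $A_1$ meets $S$, consecutive sets meet, and $u\in A_\ell$. Its \emph{length} is $\sum_i|A_i|$. Adding its sets to $S$ one at a time and using~\eqref{eq:twins}, we see that
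\begin{equation}\label{eq:route}
|M(S)\sm M(S\cup A_1\cup\dots\cup A_\ell)|\ \le\ \textstyle\sum_i|A_i|.
\end{equation}

Starting from $S=\{v\}$, we enlarge $S$ while maintaining $|M(v)\sm M(S)|\le4|S|$. Suppose that $|S|<r$ and that a shortest route from $S$ to some $u\in K\sm S$ is longer than~$2t$. As this route is shortest, only its first set meets $S$, and non-consecutive sets are disjoint. Let $A_1,\dots,A_j$ be its first initial segment of length $\lambda>2t$; then $\lambda\le3t$. Add these sets to~$S$. This increases $|S|$ by at least $(\lambda-|A_1|)/2\ge\lambda/4$, and by~\eqref{eq:route} it decreases $|M(S)|$ by at most~$\lambda$. So our inequality is maintained.

When no further step is possible, let $D=M(S)$. Since $|S|<r$ held before the last step, if there was one, we have $|M(v)\sm D|\le4r+3t$. If $|S|\ge r$ we take $R=S$. Otherwise every vertex of $K\sm S$ is reached by a route of length at most $2t$, and by~\eqref{eq:route} we may take $R=K$.
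\end{proof}

\section{Applications of the Growth Lemma}\label{sec:applgrowth}

The \emph{ball} around $v\in X$ is the set
\[ C(v)=\{u\in X\mid |M(v)\sm M(u)|\le m/20\}. \]
We first treat the small bad sets inside one ball, and then cover all the relevant ones by balls that overlap only boundedly.

We do not attempt to compute all small bad sets. Instead we keep a list $\LL$ of those encountered so far. A \emph{region} is a ball or the set~$X$. For a region $C$ and $s\ge0$, the \emph{$s$-components} of $C$ are the classes of the finest partition of $C$ in which every $A\in\LL$ with $A\sub C$ and $|A|\le s$ lies in a single class. An $s$-component with more than one element is thus the union of a connected family of bad sets of size at most~$s$.

A small bad set $A$ is \emph{new} if, for some region $C\supseteq A$, it does not lie in an $|A|$-component of~$C$. Adding a new set to $\LL$ lowers the total number of $s$-components, summed over all regions and all $s\in\{1,\dots,|X|\}$. Hence
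\begin{equation}\label{eq:new}
\text{\emph{we can add a new set to $\LL$ at most $(|X|+1)|X|^2$ times.}}
\end{equation}

\subsection{Inside a ball}

\begin{LEM}\label{lem:ball}
Let $v\in X$ satisfy $|M(v)|>(1-\eps)m$, and let $C=C(v)$. We can find either a new set, or links of total cost at most $9w(C)$ that hit every obstruction in $C$ whose first side is small and not new.
\end{LEM}

\begin{proof}
If all $\eps m$-components of $C$ have at most $m$ elements, we clear each of them and are done. Otherwise let $t\le\eps m$ be the least integer for which $C$ has a $t$-component $K$ with $|K|>m$. Note that $t\ge1$ and that $d=|C|-m$ is positive.

Each vertex of $C$ has more than $(1-\eps-1/20)m=0.9475\,m$ non-neighbours in~$M(v)$. By~\eqref{eq:codeg} there are fewer than $m^2$ non-adjacencies between $C$ and~$M(v)$. Thus $|C|<m/0.9475$, and so $d<0.06\,m$.

Apply Lemma~\ref{lem:growth} to $K$, with any $v'\in K$ and with $r=d$. We obtain a set $D'\sub M(v')$ and a set $R_1\sub C$ of exactly $d$ vertices with at most $2t$ neighbours in $D'$ each. Let $D=D'\cap M(v)$. Then
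\[ |D|\ \ge\ |M(v')\cap M(v)|-4d-3t\ >\ (0.9475-0.24-0.0075)\,m\ =\ 0.7\,m. \]

Let $R_2$ consist of $d$ vertices of $C$ with the most neighbours in $D$, and let $h$ be the least number of neighbours in $D$ of a vertex of~$R_2$. We count the edges between $C$ and~$D$. By~\eqref{eq:codeg}, each vertex of $D$ has more than $d$ neighbours in~$C$. Each vertex of $R_2$ has at most $m/20$ neighbours in $D\sub M(v)$, and each of the other $m$ vertices of $C$ has at most~$h$. Therefore $0.7\,md\le0.05\,md+mh$, that is,
\begin{equation}\label{eq:h}
h\ \ge\ 0.65\,d.
\end{equation}

Now clear all $(t-1)$-components of $C$, as well as $C\sm R_1$ and $C\sm R_2$. All these sets have at most $m$ elements, and the set $J_0$ of links bought costs at most $3w(C)$. Apply Lemma~\ref{lem:peel}. If it returns a set $J$ of links, then $J_0\cup J$ is as desired.

Otherwise it returns an obstruction $(A,B)$ in $C$ with $|A|<d/5$ that $J_0$ does not hit. Then $A$ contains some $u_1\in R_1$ and some $u_2\in R_2$. Comparing their neighbours in $D$ and using~\eqref{eq:twins}, we get
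\[ |A|\ >\ |M(u_1)\sm M(u_2)|\ \ge\ h-2t. \]
If $|A|\ge t$, this and~\eqref{eq:h} would give $3|A|>0.65\,d$, contrary to $|A|<d/5$. So $|A|\le t-1$, and in particular $A$ is small. As $J_0$ does not hit $(A,B)$, the set $A$ lies in no $(t-1)$-component of $C$, and hence in no $|A|$-component. Thus $A$ is new.
\end{proof}

\subsection{Covering by balls}

\begin{LEM}\label{lem:small}
We can find either a new set, or links of total cost at most $3889\,c\cdot z$ that hit every obstruction whose first side is small and not new.
\end{LEM}

\begin{proof}
Clear all those $\eps m$-components of $X$ that have at most $m$ elements, at a cost of at most $c\cdot z$. Let $U$ be the union of the other $\eps m$-components. It remains to deal with small bad sets $A\sub U$ that are not new.

Every $v\in U$ lies in a small bad set, so $(1-\eps)m<|M(v)|<m$. Lemma~\ref{lem:growth} with $r=t=\eps m$ gives a set $R(v)\sub U$ of at least $\eps m$ vertices such that
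\begin{equation}\label{eq:Rv}
|M(v)\sm M(u)|\le9\eps m\qquad\text{for all }u\in R(v).
\end{equation}
Since $|M(u)|$ and $|M(v)|$ differ by less than $\eps m$, these $u$ also satisfy $|M(u)\sm M(v)|\le10\eps m$. Choose a maximal set $Z\sub U$ for which the sets $R(v)$ with $v\in Z$ are pairwise disjoint.

We claim that every small bad set $A\sub U$ lies in a ball $C(v)$ with $v\in Z$. Pick $v'\in A$. By the maximality of $Z$ there are $v\in Z$ and $u\in R(v)\cap R(v')$. Using~\eqref{eq:twins} for the last summand, we have for all $x\in A$ that
\begin{align*}
|M(v)\sm M(x)|&\le|M(v)\sm M(u)|+|M(u)\sm M(v')|+|M(v')\sm M(x)|\\
&\le(9+10+1)\,\eps m=m/20.
\end{align*}

Next we claim that each $x\in X$ lies in at most $432$ of these balls. If $x\in C(v)$ with $v\in Z$, then by~\eqref{eq:Rv} each $u\in R(v)$ has
\[ |M(u)\cap M(x)|\ \ge\ |M(v)|-9\eps m-m/20\ >\ 0.925\,m. \]
By~\eqref{eq:codeg} there are fewer than $m^2$ non-adjacencies between $X$ and $M(x)$, so fewer than $m/0.925$ vertices $u$ have this property. The sets $R(v)$ being disjoint, there are fewer than $1/(0.925\,\eps)<433$ such~$v$.

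Apply Lemma~\ref{lem:ball} to every $v\in Z$. Unless this finds a new set, it yields links hitting all the remaining obstructions in question, at a cost of at most $9\sum_{v\in Z}w(C(v))\le3888\,c\cdot z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Having established~\eqref{eq:codeg}, we keep one list of subsets of $X$ and, for the mirror image, one of subsets of~$Y$. Both are initially empty.

Apply Lemma~\ref{lem:small} and its mirror image. If both return links, let $J_0$ be the set of all these links and apply Lemma~\ref{lem:large}. Should that lemma return an obstruction with a small side, this side is new, since $J_0$ does not hit the obstruction. So we either find a new set or hit all obstructions.

In the first case we add the new set to its list, discard the links found in this attempt, and try again. By~\eqref{eq:new} this happens only polynomially often. The successful attempt, together with the links bought for~\eqref{eq:codeg}, costs at most
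\[ (2+2\cdot3889+800)\,c\cdot z\ \le\ 10^4\,c\cdot z.\qedhere \]
\end{proof}

\subsection{Graphs and digraphs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider first a digraph. Let $X$ and $Y$ be copies of $V$, let $m=n-k$, and let $H$ join the two copies of each vertex. For each arc $uv$ take a link of the same cost from the copy of $u$ in $X$ to the copy of $v$ in~$Y$.

The obstructions are now the pairs of disjoint non-empty sets $A,B\sub V$ with $|V\sm(A\cup B)|<k$, and their deficiency is $k-|V\sm(A\cup B)|$. A set of arcs therefore forms a $k$-connected spanning subdigraph if and only if it hits all obstructions. The set-pair relaxation consists of the fractional covers on $X$ with values at most $1$, so we can find an optimal solution $z$ of it. By Menger's theorem, $c\cdot z$ is at most the cost of any $k$-connected spanning subdigraph. Theorem~\ref{thm:round} now gives the result.

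Given an undirected graph, replace each edge by two opposite arcs, both of the same cost as the edge. The solutions of the undirected relaxation correspond to those solutions of the directed one that agree on opposite arcs, at twice the cost. Compute an optimal such solution and round it as above. The underlying graph of the resulting $k$-connected digraph is $k$-connected, and it costs no more than that digraph.
\end{proof}

\end{document}
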